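\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{bm}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}
\newenvironment{proofof}[1]{\begin{proof}[Proof of #1]}{\end{proof}}
\setlist[enumerate]{label={\roman*.}, ref={(\roman*)}}

\newcommand{\rn}{\bm}
\newcommand{\df}{\stackrel{\text{def}}{=}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dcut}{\delta_\square}
\newcommand{\hcut}{\widehat{\delta}_\square}
\newcommand{\cin}{c^{\mathrm{in}}}
\newcommand{\cout}{c^{\mathrm{out}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\mst}{mst}
\DeclareMathOperator{\Var}{Var}

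\title{Rounding couplings of graphs:\\ the two cut distances are linearly equivalent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two graphs with the same number of vertices can be compared in the cut norm after aligning them by a bijection, or after coupling them, in which case vertices may be split. This gives two distances $\hcut\geq\dcut$. Borgs, Chayes, Lov\'asz, S\'os and Vesztergombi proved that $\hcut\leq 32\dcut^{1/67}$, and it has remained open whether a linear bound holds. We prove that $\hcut\leq C\dcut$ for an absolute constant $C$, even for arbitrary real edge weights. This confirms a conjecture of Lov\'asz up to the value of the constant.

The proof tests a coupling by vertex colorings, which turns the problem into one about flows. Its main ingredient is an integral form of Thomson's principle: every integer demand in an electrical network can be met, at a constant factor loss in energy, by an integer flow in a spectrally smaller network.
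\end{abstract}

\section{Introduction}

The theory of dense graph limits~\cite{BCLSV08,Lov12} rests on the cut distance. For two graphs $G,G'$ on $n$ vertices, the obvious way to define it is to identify the vertex sets by a bijection, take the cut norm of the difference of the adjacency matrices, and minimize over bijections. The result is denoted by $\hcut(G,G')$. The distance $\dcut(G,G')$ that the theory actually uses allows each vertex of $G$ to be distributed over many vertices of $G'$. In other words, it minimizes over \emph{couplings}, also called fractional overlays. It is $\dcut$ that extends to graphs of different sizes and to graphons, whereas it is $\hcut$ that says how well the two given graphs can be matched.

Clearly $\dcut\leq\hcut$, and the inequality can be strict. In the other direction, Borgs, Chayes, Lov\'asz, S\'os and Vesztergombi~\cite[Theorem~2.3]{BCLSV08} proved that
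\begin{align}\label{eq:old}
\hcut(G,G') &\leq 32\,\dcut(G,G')^{1/67}.
\end{align}
There are also estimates that depend on $n$, notably Alon's bound $\hcut\leq\dcut+O(1/\sqrt{\log n})$ (see~\cite[Ch.~9]{Lov12}). For the edit distance, Pikhurko~\cite{Pik10} showed that bijections and couplings are within a factor of $3$ of each other. Lov\'asz~\cite{Lov09,Lov12} conjectured that the two cut distances are linearly related as well, and proposed the factor $2$ for simple graphs. To our knowledge, no bound of the form $\hcut=O(\dcut)$ has been known, and~\eqref{eq:old} is the best published bound that is uniform in $n$.

In this paper we prove the linear bound
\begin{align*}
\hcut(G,G') &\leq 3\cdot 10^6\,\dcut(G,G').
\end{align*}
It holds for all real matrices, with no assumption of symmetry or boundedness. The constant has not been optimized, and we do not decide whether it can be lowered to $2$.

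\medskip
A related viewpoint appears in the work of Coregliano and Razborov~\cite{CR20} on quasirandomness. They study a limit object through its couplings with objects of low rank, the simplest of which are vertex colorings. Their guiding principle is that such a test interacts with the object only through its low-order coordinates~\cite[Scts.~4 and~6]{CR20}. They also show that any coupling can be realized over a prescribed ground space once a dummy variable is added~\cite[Proposition~4.3]{CR20}. The present problem, which they do not consider, asks what it costs to do without the dummy variable when the ground space is finite. Our argument has three parts, the first of which resembles their principle.

\begin{description}
\item[Tests are flows.] The cut norm tests a coupling by a pair of colorings. A coloring affects each of the two graphs only through its marginal on the vertices of that graph. If we regard the coupling as a flow from $V(G)$ to $V(G')$, then a color class is a subflow, and its two marginals form its divergence. So a bijection need not resemble the coupling, or even be contained in its support. It is enough that its subflows have divergences that the coupling can route cheaply. By Grothendieck's inequality, the cost can be measured by the energy in a single electrical network.

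\item[Rounding.] Suppose that a flow carries at least a constant amount across every cut. Then the network has a spanning tree whose total effective resistance is comparable to the energy of the flow. In this situation we obtain an integer flow from the solution of the Kadison--Singer problem and an inequality for squared effective resistances.

\item[Splitting.] In general there are cuts that carry very little flow, and an integer flow cannot afford to cross them. We detach a minimal set bounded by such a cut and replace the current passing through it by new edges. This may have to be repeated many times, and the difficulty is to keep the losses from multiplying. The integrality of the demand, together with the fact that an electrical flow has a potential, shows that the passing current needs only a small fraction of the energy inside the set. The losses then telescope.
\end{description}

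Several of our tools have a history in neighboring problems. Grothendieck's inequality was applied to the cut norm by Alon and Naor~\cite{AN06}. Sampling by effective resistances is due to Spielman and Srivastava~\cite{SS11}, and its combination with the theorem of Marcus, Spielman and Srivastava~\cite{MSS15} is well known (see, e.g.,~\cite{HO14,FS19}). Thin subgraphs, circulation theorems and the addition of new edges under a domination constraint appear in work on the asymmetric traveling salesman problem~\cite{AGMOS17,AO15}. The bijection that we construct satisfies a weak, Hilbert space version of the thinness condition for matchings proposed by Anari, Charikar and Ramakrishnan~\cite{ACR23}.

\medskip
Section~\ref{sec:prelim} fixes notation and lists the results we quote, and Section~\ref{sec:main} states our theorems. The three parts of the argument occupy Sections~\ref{sec:tests}, \ref{sec:rounding} and~\ref{sec:splitting}. Section~\ref{sec:concl} discusses what remains open.

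\section{Preliminaries and notation}
\label{sec:prelim}

We write $[n]\df\{1,\ldots,n\}$. For real functions $b,\theta$ on a finite set $V$ and $U\subseteq V$, we put $b(U)\df\sum_{v\in U}b(v)$ and $\langle b,\theta\rangle\df\sum_{v\in V}b(v)\theta(v)$. The indicator of a point $v$ is $1_v$. Random variables are set in bold.

\subsection{Couplings and cut distances}

A graph on $[n]$, weighted or not, is identified with its adjacency matrix.

\begin{definition}[couplings and cut distances]
A \emph{coupling} on $[n]$ is a non-negative $n\times n$ matrix $X$ whose row and column sums are all equal to $1$. A permutation $\sigma$ of $[n]$ is identified with the coupling that has ones in the positions $(i,\sigma(i))$. For $A,A'\in\RR^{n\times n}$, let
\begin{align*}
d_\square(A,A';X) &\df \frac{1}{n^2}\max_{S,T\subseteq[n]^2}
\Biggl\lvert\sum_{\substack{(i,j)\in S\\(k,l)\in T}}X_{ij}X_{kl}(A_{ik}-A'_{jl})\Biggr\rvert.
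\end{align*}
The minimum of this quantity over all couplings is $\dcut(A,A')$, and its minimum over all permutations is $\hcut(A,A')$.
\end{definition}

These are the distances of~\cite{BCLSV08}, where $X/n$ is called a fractional overlay. In particular, for graphs $\dcut$ agrees with the cut distance of the associated step graphons.

\subsection{Networks and flows}

\begin{definition}[networks, flows and energy]
A \emph{network} on a finite set $V$ assigns a conductance $c_e\geq0$ to each pair $e\in\binom V2$. It is \emph{connected} if the pairs of positive conductance form a connected graph on $V$. Its quadratic form is
\begin{align*}
Q_c(\theta) &\df \sum_{\{u,v\}}c_{uv}(\theta(u)-\theta(v))^2 \qquad(\theta\in\RR^V).
\end{align*}
A \emph{flow} is an antisymmetric function $F\colon V^2\to\RR$. For $e=\{u,v\}$ we write $\lvert F_e\rvert\df\lvert F(u,v)\rvert$. The \emph{divergence} and the \emph{energy} of $F$ are
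\begin{align*}
\dv F(u) &\df \sum_{v}F(u,v), & \cE_c(F) &\df \sum_e\frac{\lvert F_e\rvert^2}{c_e},
\end{align*}
where $0/0=0$ and $x/0=\infty$ for $x>0$. The energy of a \emph{demand} $b\in\RR^V$ is
\begin{align*}
E_c(b) &\df \inf\{\cE_c(F)\mid\dv F=b\}\in[0,\infty].
\end{align*}
If $c$ is connected, the \emph{effective resistance} of $e=\{u,v\}$ is $R^c_e\df E_c(1_u-1_v)$, and $\mst(c)$ is the minimum of $\sum_{e\in T}R^c_e$ over all spanning trees $T$ of the complete graph on $V$.
\end{definition}

Summation by parts gives
\begin{align}\label{eq:parts}
\langle\dv F,\theta\rangle &= \sum_{\{u,v\}}F(u,v)(\theta(u)-\theta(v)).
\end{align}
We use the following textbook facts; see~\cite[Ch.~2]{LP16} for electrical networks and~\cite[Ch.~11]{Sch03} for flows with bounds.

\begin{description}
\item[Duality.] With the above conventions on division by zero,
\begin{align}\label{eq:dual}
E_c(b) &= \sup_\theta\frac{\langle b,\theta\rangle^2}{Q_c(\theta)}.
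\end{align}
If $E_c(b)<\infty$, it is attained by the \emph{electrical flow}, which has the form $F(u,v)=c_{uv}(\varphi(u)-\varphi(v))$ for some \emph{potential} $\varphi\in\RR^V$.

\item[Elimination.] Let $v\in V$ and $D\df\sum_uc_{uv}$. \emph{Eliminating} $v$ produces the network $c'$ on $V\setminus\{v\}$ with $c'_{uw}\df c_{uw}+c_{uv}c_{vw}/D$; if $D=0$ we simply delete $v$. The value $Q_{c'}(\theta)$ is the minimum of $Q_c$ over all extensions of $\theta$ to $v$. By~\eqref{eq:dual}, elimination preserves the energy of demands that vanish at $v$. In particular, it preserves the effective resistances between the remaining vertices.

\item[Resistance vectors.] Let $c$ be connected, let $L$ be the symmetric matrix of $Q_c$ and let $L^+$ be its pseudoinverse. The vectors $a_v\df(L^+)^{1/2}1_v$ satisfy
\begin{align}\label{eq:vectors}
\lVert a_u-a_v\rVert^2 &= R^c_{uv}, & \langle a_u-a_v,L^{1/2}\theta\rangle &= \theta(u)-\theta(v).
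\end{align}

\item[Flows with bounds.] Consider a digraph on $V$ with real bounds $p_e\leq q_e$ on its arcs, and let $b(V)=0$. By the Gale--Hoffman theorem, a flow with divergence $b$ that respects the bounds exists if and only if
\begin{align}\label{eq:gale}
b(U) &\leq \sum_{e\text{ leaves }U}q_e-\sum_{e\text{ enters }U}p_e \qquad(U\subseteq V).
\end{align}
If $b$ and the bounds are integral, every such flow is a convex combination of integer ones.
\end{description}

\subsection{Two theorems from functional analysis}

The first is Grothendieck's inequality in its factorization form, with the real Grothendieck constant rounded up to $2$.

\begin{theorem}[Grothendieck, see~\cite{Pis12}]\label{thm:GT}
Let $\Omega$ be a non-empty finite set and let $B$ be a bilinear form on $\RR^\Omega$ with $\lvert B(x,y)\rvert\leq t\lVert x\rVert_\infty\lVert y\rVert_\infty$ for all $x,y$. Then there are probability measures $\mu,\nu$ on $\Omega$ such that $\lvert B(x,y)\rvert\leq2t\lVert x\rVert_{L^2(\mu)}\lVert y\rVert_{L^2(\nu)}$ for all $x,y$.
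\end{theorem}

The second is a two-sided form of the main theorem of~\cite{MSS15}. The matrix norms in it are operator norms.

\begin{theorem}[Kyng--Luh--Song~\cite{KLS20}]\label{thm:KLS}
Let $\rn\xi_1,\ldots,\rn\xi_N$ be independent real random variables with finite supports and let $w_1,\ldots,w_N\in\RR^d$. Then there are values $\xi_i$ in the support of $\rn\xi_i$ such that
\begin{align*}
\Bigl\lVert\sum_i(\xi_i-\EE[\rn\xi_i])w_iw_i^\top\Bigr\rVert
&\leq 4\Bigl\lVert\sum_i\Var[\rn\xi_i](w_iw_i^\top)^2\Bigr\rVert^{1/2}.
\end{align*}
\end{theorem}

\section{Main results}
\label{sec:main}

From now on, $C\df3\cdot10^6$.

\begin{theorem}[Linear equivalence]\label{thm:main}
For every $n$ and all $A,A'\in\RR^{n\times n}$,
\begin{align*}
\dcut(A,A') &\leq \hcut(A,A') \leq C\,\dcut(A,A').
\end{align*}
\end{theorem}

The following familiar example shows that in this generality the constant cannot be smaller than $2$.

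\begin{example}\label{ex:two}
Let $n=2$, let $A$ be the identity matrix and let $A'$ be the adjacency matrix of an edge. Then $\hcut(A,A')=1/4$. If we name the two vertices $\pm1$, then $A_{ik}-A'_{jl}=(ik+jl)/2$. Every sum of distinct vectors from $\{\pm1\}^2$ has length at most $2$, so the coupling with all entries $1/2$ gives $\dcut(A,A')\leq1/8$.
\end{example}

Theorem~\ref{thm:main} is the case $m=1$ of the next statement, applied to an optimal coupling.

\begin{theorem}[Rounding of couplings]\label{thm:simultaneous}
Let $X$ be a coupling on $[n]$ and let $A_s,A'_s\in\RR^{n\times n}$ for $s\in[m]$. There is a permutation $\sigma$ of $[n]$ such that
\begin{align*}
d_\square(A_s,A'_s;\sigma) &\leq Cm\,d_\square(A_s,A'_s;X) \qquad(s\in[m]).
\end{align*}
\end{theorem}

For instance, a finite relational language has only finitely many inequivalent quantifier-free formulas in two variables. So a coupling of two structures on $[n]$ can be rounded to one bijection that serves, up to a factor depending only on the language, for all graphs obtained from them by open interpretations. This is the kind of compatibility that is called naturality in~\cite{CR20}.

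Theorem~\ref{thm:main} also lets us label a graph so that it is close to a given graphon. Let $W_G$ be the step graphon of a labeled graph $G$, and let $W_n$ be obtained from a graphon $W$ by averaging over the squares of the $n\times n$ grid.

\begin{corollary}\label{cor:graphon}
For every graphon $W$, every graph $G$ on $n$ vertices can be labeled so that
\begin{align*}
\lVert W_G-W\rVert_\square &\leq C\,\dcut(W_G,W)+(C+1)\lVert W-W_n\rVert_\square.
\end{align*}
\end{corollary}

All of the above is derived from the following theorem on networks.

\begin{theorem}[Integral Thomson principle]\label{thm:thomson}
Let $c$ be a network on $V$ and let $b\in\ZZ^V$ satisfy $E_c(b)<\infty$. Then there are a network $\gamma$ on $V$ and an integer flow $J$ such that
\begin{align*}
Q_\gamma &\leq Q_c, & \dv J &= b, & \cE_\gamma(J) &\leq 10^5E_c(b).
\end{align*}
\end{theorem}

It is essential here that $\gamma$ may use pairs that have conductance zero in $c$.

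\begin{example}
Join $u$ and $v$ by $k$ internally disjoint paths of length two with unit conductances, and let $b=1_u-1_v$, so that $E_c(b)=2/k$. Suppose $\gamma$ is supported on these paths and $Q_\gamma\leq Q_c$. Testing with the indicator of a middle vertex shows that the two conductances on each path sum to at most $2$. Hence every integer flow with divergence $b$ has energy at least $2$. On the other hand, the single new edge $\{u,v\}$ with conductance $k/2$ carries an integer flow with no loss at all.
\end{example}

Theorem~\ref{thm:simultaneous} and Corollary~\ref{cor:graphon} are deduced from Theorem~\ref{thm:thomson} in Section~\ref{sec:tests}. Theorem~\ref{thm:thomson} is proved in Sections~\ref{sec:rounding} and~\ref{sec:splitting}, which do not depend on Section~\ref{sec:tests}.

\section{Tests as flows}
\label{sec:tests}

In this section $V\df\{1,\ldots,n\}\cup\{\bar1,\ldots,\bar n\}$ consists of two disjoint copies of $[n]$, and $b$ is the demand with $b(i)=1$ and $b(\bar\jmath)=-1$. We identify a matrix $f\in\RR^{n\times n}$ with the flow that sends $f_{ij}$ from $i$ to $\bar\jmath$. Thus every coupling is a flow with divergence $b$.

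For $A,A'\in\RR^{n\times n}$, define a bilinear form on demands by
\begin{align*}
\Lambda_{A,A'}(\beta,\beta') &\df \sum_{i,k}\beta(i)\beta'(k)A_{ik}-\sum_{j,l}\beta(\bar\jmath)\beta'(\bar l)A'_{jl}.
\end{align*}
The divergence of $f$ consists of its row sums and its negated column sums. Therefore
\begin{align}\label{eq:marginals}
\sum_{i,j,k,l}f_{ij}g_{kl}(A_{ik}-A'_{jl}) &= \Lambda_{A,A'}(\dv f,\dv g)
\end{align}
for all $f,g\in\RR^{n\times n}$. This is the precise sense in which a test is seen only through its marginals. It allows us to transfer a bound from one coupling to another with a different support.

\begin{lemma}\label{lem:network}
In the setting of Theorem~\ref{thm:simultaneous}, let $d_s\df d_\square(A_s,A'_s;X)$. There is a network $c$ on $V$ such that $E_c(b)\leq1$ and
\begin{align*}
\lvert\Lambda_{A_s,A'_s}(\beta,\beta')\rvert &\leq 24mn^2d_s\sqrt{E_c(\beta)E_c(\beta')}
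\end{align*}
for all $s\in[m]$ and all demands $\beta,\beta'$ of finite energy.
\end{lemma}

\begin{proof}
Let $\Omega\subseteq[n]^2$ be the support of $X$. For $x,y\in\RR^\Omega$, put
\begin{align*}
B_s(x,y) &\df \sum_{(i,j),(k,l)\in\Omega}x_{ij}X_{ij}\,y_{kl}X_{kl}\,\bigl((A_s)_{ik}-(A'_s)_{jl}\bigr).
\end{align*}
We have $\lvert B_s(x,y)\rvert\leq n^2d_s$ for $0$-$1$ vectors, and hence for all $x,y\in[0,1]^\Omega$ by bilinearity. Splitting into positive and negative parts, we get $\lvert B_s(x,y)\rvert\leq4n^2d_s\lVert x\rVert_\infty\lVert y\rVert_\infty$ in general.

Let $\mu_s,\nu_s$ be given by Theorem~\ref{thm:GT}, and define a strictly positive probability measure on $\Omega$ by
\begin{align*}
\rho &\df \frac{1}{3\lvert\Omega\rvert}+\frac{1}{3m}\sum_{s\in[m]}(\mu_s+\nu_s).
\end{align*}
Since $\mu_s,\nu_s\leq3m\rho$, we have
\begin{align}\label{eq:rho}
\lvert B_s(x,y)\rvert &\leq 24mn^2d_s\lVert x\rVert_{L^2(\rho)}\lVert y\rVert_{L^2(\rho)}.
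\end{align}

For $(i,j)\in\Omega$, give the pair $\{i,\bar\jmath\}$ conductance $X_{ij}^2/\rho_{ij}$, and give all other pairs conductance zero. The flows of finite energy in this network $c$ are exactly the matrices $f_{ij}=x_{ij}X_{ij}$ with $x\in\RR^\Omega$, and $\cE_c(f)=\lVert x\rVert^2_{L^2(\rho)}$. Taking $x=1$ gives $E_c(b)\leq1$. The other assertion follows by applying~\eqref{eq:marginals} and~\eqref{eq:rho} to the electrical flows of $\beta$ and $\beta'$.
\end{proof}

\begin{lemma}\label{lem:matching}
Let $c$ be a network on $V$ with $E_c(b)\leq1$. There is a permutation $\sigma$ of $[n]$ such that
\begin{align*}
\sum_{i\in[n]}\bigl\lvert\theta(i)-\theta(\overline{\sigma(i)})\bigr\rvert &\leq \sqrt{10^5Q_c(\theta)} \qquad(\theta\in\RR^V).
\end{align*}
\end{lemma}

\begin{proof}
Take $\gamma$ and $J$ from Theorem~\ref{thm:thomson}. Replace each pair $e$ by $\lvert J_e\rvert$ parallel arcs in the direction of $J$. In this multidigraph, outdegree minus indegree equals $b$. Hence it contains $n$ arc-disjoint directed paths such that each $i$ is the start of exactly one path and each $\bar\jmath$ is the end of exactly one. Let the path starting at $i$ end at $\overline{\sigma(i)}$. By the triangle inequality and the Cauchy--Schwarz inequality,
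\begin{align*}
\sum_i\bigl\lvert\theta(i)-\theta(\overline{\sigma(i)})\bigr\rvert
&\leq \sum_{\{u,v\}}\lvert J(u,v)\rvert\,\lvert\theta(u)-\theta(v)\rvert
\leq \sqrt{\cE_\gamma(J)Q_\gamma(\theta)},
\end{align*}
and the last expression is at most $\sqrt{10^5Q_c(\theta)}$.
\end{proof}

\begin{proofof}{Theorems~\ref{thm:simultaneous} and~\ref{thm:main}}
Take $c$ from Lemma~\ref{lem:network} and $\sigma$ from Lemma~\ref{lem:matching}. For $S\subseteq[n]^2$, let $f^S$ be the permutation matrix of $\sigma$ with all entries outside $S$ replaced by zeros. By~\eqref{eq:parts} and Lemma~\ref{lem:matching}, we have $\langle\dv f^S,\theta\rangle^2\leq10^5Q_c(\theta)$ for all $\theta$. So $E_c(\dv f^S)\leq10^5$ by~\eqref{eq:dual}. Now~\eqref{eq:marginals} and Lemma~\ref{lem:network} give
\begin{align*}
d_\square(A_s,A'_s;\sigma)
&= \frac{1}{n^2}\max_{S,T}\lvert\Lambda_{A_s,A'_s}(\dv f^S,\dv f^T)\rvert
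\leq 24\cdot10^5md_s \leq Cmd_s.
\end{align*}
This proves Theorem~\ref{thm:simultaneous}, and with it the non-trivial inequality of Theorem~\ref{thm:main}.
\end{proofof}

\begin{proofof}{Corollary~\ref{cor:graphon}}
Apply Theorem~\ref{thm:main} to $G$ and the $n\times n$ matrix of values of $W_n$. We get a labeling with
\begin{align*}
\lVert W_G-W_n\rVert_\square &\leq C\,\dcut(W_G,W_n) \leq C\,\dcut(W_G,W)+C\lVert W-W_n\rVert_\square.
\end{align*}
One more application of the triangle inequality finishes the proof.
\end{proofof}

\section{Rounding in a connected network}
\label{sec:rounding}

The goal of this section is a version of Theorem~\ref{thm:thomson} with an error term that involves $\mst(c)$ (Lemma~\ref{lem:round}). We begin with the inequality for squared resistances. It may be compared with Foster's identity $\sum_ec_eR^c_e=\lvert V\rvert-1$.

\begin{lemma}\label{lem:squares}
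Every connected network $c$ satisfies
\begin{align*}
\Phi(c) &\df \sum_ec_e(R^c_e)^2 \leq 2\mst(c).
\end{align*}
\end{lemma}

\begin{proof}
We use induction on $\lvert V\rvert$; both sides vanish if $\lvert V\rvert=1$. Let $v$ be a leaf of a tree attaining $\mst(c)$, let $v'$ be its neighbor in that tree, and let $c'$ be obtained by eliminating $v$. Then $c'$ is connected and $\mst(c')\leq\mst(c)-R^c_{vv'}$. So it suffices to show that $\Phi(c)-\Phi(c')\leq2R^c_{vv'}$.

Let $D\df\sum_uc_{uv}$ and $p_u\df c_{uv}/D$ for $u\neq v$. With the resistance vectors of $c$, put $\bar a\df\sum_{u\neq v}p_ua_u$ and $y_u\df a_u-\bar a$. Since $L1_v=D(1_v-\sum_up_u1_u)$, we have $a_v-\bar a=L^{1/2}1_v/D$. This vector has squared length $1/D$. By~\eqref{eq:vectors} it is orthogonal to $a_u-a_w$ for all $u,w\neq v$, and hence to every $y_u$ with $u\neq v$. Therefore
\begin{align}\label{eq:pythagoras}
R^c_{uv} &= \frac1D+\lVert y_u\rVert^2 \qquad(u\neq v).
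\end{align}

Let $\rn y,\rn y'$ be independent copies of $y_{\rn u}$, where $\rn u$ has distribution $p$. They have mean zero. Put $s\df\EE\lVert\rn y\rVert^2$. By~\eqref{eq:pythagoras}, the pairs containing $v$ contribute
\begin{align*}
D\,\EE\Bigl(\frac1D+\lVert\rn y\rVert^2\Bigr)^2 &= \frac1D+2s+D\,\EE\lVert\rn y\rVert^4
\end{align*}
to $\Phi(c)$. Elimination removes these pairs, keeps the remaining resistances, and adds $Dp_up_w$ to the conductance of each pair $\{u,w\}$. The added conductances contribute
\begin{align*}
\frac D2\,\EE\lVert\rn y-\rn y'\rVert^4
&= D\,\EE\lVert\rn y\rVert^4+Ds^2+2D\,\EE\langle\rn y,\rn y'\rangle^2
\end{align*}
to $\Phi(c')$; here we expanded the square and used $\EE[\lVert\rn y\rVert^2\langle\rn y,\rn y'\rangle]=0$. Subtracting, we get
\begin{align*}
\Phi(c)-\Phi(c') &\leq \frac1D+2s-Ds^2 = \frac2D-D\Bigl(s-\frac1D\Bigr)^2 \leq \frac2D.
\end{align*}
By~\eqref{eq:pythagoras}, this is at most $2R^c_{vv'}$.
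\end{proof}

For a flow $F$ on $V$ and $U\subseteq V$, let
\begin{align*}
\partial_F(U) &\df \sum_{u\in U,\ v\in V\setminus U}\lvert F(u,v)\rvert
\end{align*}
be the total amount that crosses the boundary of $U$ in either direction.

\begin{lemma}\label{lem:mst}
Let $\lambda>0$ and let $F$ be a flow of finite energy in $c$ such that $\partial_F(U)\geq\lambda$ for every non-empty $U\subsetneq V$. Then $c$ is connected and $\mst(c)\leq8\cE_c(F)/\lambda^2$.
\end{lemma}

\begin{proof}
Connectivity is clear, since $F$ vanishes on pairs of conductance zero. Let $k(r)$ be the number of components of the graph formed by the pairs with $R^c_e\leq r$. Kruskal's algorithm shows that $\mst(c)=\int_0^\infty(k(r)-1)\,dr$. If $k(r)\geq2$, summing the hypothesis over the components gives $\sum_{e\colon R^c_e>r}\lvert F_e\rvert\geq\lambda k(r)/2$. Integrating over $r$, and then using the Cauchy--Schwarz inequality and Lemma~\ref{lem:squares}, we obtain
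\begin{align*}
\mst(c) &\leq \frac2\lambda\sum_e\lvert F_e\rvert R^c_e
\leq \frac2\lambda\sqrt{\cE_c(F)\Phi(c)}
\leq \frac2\lambda\sqrt{2\cE_c(F)\mst(c)}.
\end{align*}
This rearranges to the stated bound.
\end{proof}

The next lemma is a standard consequence of Theorem~\ref{thm:KLS}. It removes all conductances that are small on the scale set by the effective resistance.

\begin{lemma}\label{lem:sparsify}
For every connected network $c$ there is a network $\xi$ on the same set such that $\frac12Q_c\leq Q_\xi\leq\frac32Q_c$ and, for every pair $e$, either $\xi_e=0$ or $\xi_e\geq1/(64R^c_e)$.
\end{lemma}

\begin{proof}
For $e=\{u,v\}$, let $w_e\df a_u-a_v$, with either choice of sign. Then $\sum_ec_ew_ew_e^\top=(L^+)^{1/2}L(L^+)^{1/2}$ is an orthogonal projection, and $(w_ew_e^\top)^2=R^c_ew_ew_e^\top$.

Independently for each $e$, round $c_e$ up or down to an integer multiple $\rn\xi_e$ of $1/(64R^c_e)$, in such a way that $\EE[\rn\xi_e]=c_e$. Then $\Var[\rn\xi_e]\leq c_e/(64R^c_e)$, so $\lVert\sum_e\Var[\rn\xi_e](w_ew_e^\top)^2\rVert\leq1/64$. By Theorem~\ref{thm:KLS}, some outcome $\xi$ satisfies $\lVert\sum_e(\xi_e-c_e)w_ew_e^\top\rVert\leq1/2$. Evaluating this quadratic form at $L^{1/2}\theta$ and using~\eqref{eq:vectors}, we get $\lvert Q_\xi(\theta)-Q_c(\theta)\rvert\leq Q_c(\theta)/2$.
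\end{proof}

\begin{lemma}\label{lem:round}
Let $c$ be a connected network on $V$ and let $b\in\ZZ^V$ satisfy $b(V)=0$. Then there are a network $\gamma$ with $Q_\gamma\leq Q_c$ and an integer flow $J$ with $\dv J=b$ such that
\begin{align*}
\cE_\gamma(J) &\leq 3E_c(b)+408\sqrt{E_c(b)\mst(c)}.
\end{align*}
\end{lemma}

\begin{proof}
Take $\xi$ from Lemma~\ref{lem:sparsify}. It is connected, and~\eqref{eq:dual} gives $E_\xi(b)\leq2E_c(b)$ and $\frac23R^c_e\leq R^\xi_e\leq2R^c_e$. All sums below run over the pairs with $\xi_e>0$. By Lemma~\ref{lem:squares} applied to $\xi$,
\begin{align}\label{eq:total}
\sum_e\frac1{\xi_e} &\leq 64^2\sum_e\xi_e(R^c_e)^2
\leq 64^2\cdot\frac94\cdot2\mst(\xi)
\leq 192^2\mst(c).
\end{align}

Let $F$ be the electrical flow of $b$ in $\xi$. Orient the pairs along $F$ and impose the bounds $\lfloor\lvert F_e\rvert\rfloor$ and $\lceil\lvert F_e\rvert\rceil$. Since $b$ is integral, $F$ is the mean of a random integer flow $\rn J$ with divergence $b$ that respects these bounds. This flow vanishes wherever $F$ does, and $\EE\lvert\rn J_e\rvert^2\leq\lvert F_e\rvert^2+\lvert F_e\rvert$. So by the Cauchy--Schwarz inequality and~\eqref{eq:total}, some outcome $J$ satisfies
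\begin{align*}
\cE_\xi(J) &\leq \cE_\xi(F)+\sum_e\frac{\lvert F_e\rvert}{\xi_e}
\leq 2E_c(b)+192\sqrt{2E_c(b)\mst(c)}.
\end{align*}
It remains to put $\gamma\df\frac23\xi$ and to note that $288\sqrt2<408$.
\end{proof}

\section{Splitting a network}
\label{sec:splitting}

Lemma~\ref{lem:round} suffices when $\mst(c)=O(E_c(b))$, but in general $\mst(c)$ can be arbitrarily large compared with $E_c(b)$. The next lemma detaches a piece of the network whose rounding cost is paid for by the resulting drop in energy. We regard networks and flows on a subset of $V$ as extended to $V$ by zero.

\begin{lemma}[Splitting]\label{lem:split}
Let $c$ be a network on a non-empty set $V$ and let $b\in\ZZ^V$ satisfy $E_c(b)<\infty$. Then there are a non-empty set $S\subseteq V$ with $b(S)=0$, a connected network $\cin$ on $S$, a network $\cout$ on $V\setminus S$ and a number $h\geq0$ with the following properties.
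\begin{enumerate}
\item $Q_{\cin}+Q_{\cout}\leq Q_c$.\label{it:dom}
\item $\mst(\cin)\leq2^{12}h$.\label{it:mst}
\item $E_{\cin}(b\vert_S)\leq3h$.\label{it:in}
\item $E_{\cout}(b\vert_{V\setminus S})\leq E_c(b)-h/2$.\label{it:out}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F$ be the electrical flow of $b$ and let $\varphi$ be its potential. Let $S$ be minimal under inclusion among the non-empty sets with
\begin{align*}
\partial_F(S) &< 1/8;
\end{align*}
such sets exist because $\partial_F(V)=0$. The integer $b(S)$ has absolute value at most $\partial_F(S)$, so $b(S)=0$. Consequently, the total flow entering $S$ equals the total flow leaving it, and each is less than $1/16$.

Let $F^S$ be the restriction of $F$ to the pairs inside $S$, and put $h\df\cE_c(F^S)$. Define $\cin_e\df c_e/2$ for the pairs inside $S$, and obtain $\cout$ from the network $c-\cin$ by eliminating all vertices of $S$. Then $Q_{\cout}\leq Q_{c-\cin}=Q_c-Q_{\cin}$, which is~\ref{it:dom}.

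For every non-empty $U\subsetneq S$, the minimality of $S$ gives
\begin{align*}
2\partial_{F^S}(U) &= \partial_F(U)+\partial_F(S\setminus U)-\partial_F(S) \geq 1/8.
\end{align*}
Since $\cE_{\cin}(F^S)=2h$, Lemma~\ref{lem:mst} with $\lambda=1/16$ shows that $\cin$ is connected and that~\ref{it:mst} holds.

For the other two items we need to know that the cuts defined by the potential carry much more than $1/16$.

\begin{claim}\label{clm:osc}
We have $\max_S\varphi-\min_S\varphi\leq\frac{16}{15}h$.
\end{claim}

\begin{proof}
Let $\min_S\varphi\leq t<\max_S\varphi$ and $U_t\df\{v\in S\mid\varphi(v)>t\}$. This is a non-empty proper subset of $S$. Current runs from higher to lower potential, so all flow entering $U_t$ comes from $V\setminus S$, and its total is less than $1/16$.

If $b(U_t)\leq0$, then the flow leaving $U_t$ is also less than $1/16$, which contradicts the minimality of $S$. As $b$ is integral, we conclude that $b(U_t)\geq1$. So at least one unit leaves $U_t$, and less than $1/16$ of a unit goes to $V\setminus S$. Hence $\partial_{F^S}(U_t)\geq15/16$, and
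\begin{align*}
h &= \sum_{\{u,v\}\subseteq S}\lvert F(u,v)\rvert\,\lvert\varphi(u)-\varphi(v)\rvert
= \int_{\min_S\varphi}^{\max_S\varphi}\partial_{F^S}(U_t)\,dt
\geq \frac{15}{16}\bigl(\max_S\varphi-\min_S\varphi\bigr). \qedhere
\end{align*}
\end{proof}

For $v\in S$, let $\beta(v)\df\sum_{u\notin S}F(u,v)$ be the net flow that $v$ receives from outside. Then $\dv F^S=b+\beta$ on $S$. Moreover, $\beta(S)=0$ and $\beta(U)\leq1/16$ for all $U\subseteq S$. Form a digraph on $S$ by directing each pair with $\lvert F_e\rvert>0$ along $F$. For an arc $e=(u,v)$ we write $F_e=F(u,v)>0$, and we use the same notation for other flows.

The demand $\beta$ represents the current passing through $S$. We now show that it can be routed using only a small part of the energy $h$.

\begin{claim}\label{clm:through}
There is a flow $\Psi$ on this digraph such that
\begin{align*}
\dv\Psi &= \beta, & -F_e/15 &\leq \Psi_e\leq F_e\ \text{ for every arc $e$}, & \cE_c(\Psi) &\leq h/5.
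\end{align*}
\end{claim}

\begin{proof}
For $U\subseteq S$, let $F^+(U)$ and $F^-(U)$ be the sums of $F_e$ over the arcs of the digraph that leave and enter $U$, respectively. Then $F^+(U)-F^-(U)=b(U)+\beta(U)$. For the prescribed bounds, condition~\eqref{eq:gale} reads
\begin{align*}
\beta(U) &\leq F^+(U)+F^-(U)/15.
\end{align*}
If $b(U)\geq0$, it holds because $F^+(U)\geq\beta(U)$. Otherwise $b(U)\leq-1$, so $F^-(U)\geq1-\beta(U)\geq15/16$, and therefore $F^-(U)/15\geq1/16\geq\beta(U)$. Thus a flow $\Psi$ with the required divergence and bounds exists.

To estimate its energy, let $\ell_e\df F_e/c_e>0$ be the drop in potential along the arc $e$, so that $\sum_eF_e\ell_e=h$. The positive and negative parts of $\beta$ have the same total, which is at most $1/16$. By~\eqref{eq:parts} and Claim~\ref{clm:osc},
\begin{align*}
\sum_e\Psi_e\ell_e &= \sum_{v\in S}\beta(v)\varphi(v)
\leq \frac1{16}\bigl(\max_S\varphi-\min_S\varphi\bigr) \leq \frac h{15}.
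\end{align*}
The bounds on $\Psi$ imply both $\lvert\Psi_e\rvert\leq F_e$ and $\lvert\Psi_e\rvert\leq\Psi_e+2F_e/15$. Hence
\begin{align*}
\cE_c(\Psi) &\leq \sum_e\lvert\Psi_e\rvert\ell_e \leq \frac h{15}+\frac{2h}{15} = \frac h5. \qedhere
\end{align*}
\end{proof}

The flow $F^S-\Psi$ has divergence $b\vert_S$, and its absolute value on each arc is at most $\frac{16}{15}F_e$. Its energy in $\cin$ is thus at most $2(16/15)^2h\leq3h$. This proves~\ref{it:in}.

The flow $F-F^S+\Psi$ has divergence $0$ on $S$ and $b$ on $V\setminus S$. It equals $\Psi$ on the pairs inside $S$ and $F$ on all other pairs. So its energy in $c-\cin$ is
\begin{align*}
E_c(b)-h+2\cE_c(\Psi) &\leq E_c(b)-\frac{3h}{5}.
\end{align*}
Eliminating $S$ does not change the energy of a demand that vanishes on $S$, and~\ref{it:out} follows.
\end{proof}

\begin{proofof}{Theorem~\ref{thm:thomson}}
We use induction on $\lvert V\rvert$, the case $V=\emptyset$ being vacuous. Take $S$, $\cin$, $\cout$ and $h$ from Lemma~\ref{lem:split}.

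Apply Lemma~\ref{lem:round} to $\cin$ and $b\vert_S$. It gives a network $\gamma^1$ on $S$ with $Q_{\gamma^1}\leq Q_{\cin}$ and an integer flow $J^1$ with divergence $b\vert_S$. By items~\ref{it:mst} and~\ref{it:in},
\begin{align*}
\cE_{\gamma^1}(J^1) &\leq 9h+408\cdot64\sqrt3\,h \leq 5\cdot10^4h.
\end{align*}
Apply the inductive hypothesis to $\cout$ and $b\vert_{V\setminus S}$. It gives a network $\gamma^2$ on $V\setminus S$ with $Q_{\gamma^2}\leq Q_{\cout}$ and an integer flow $J^2$ with divergence $b\vert_{V\setminus S}$. By item~\ref{it:out},
\begin{align*}
\cE_{\gamma^2}(J^2) &\leq 10^5E_c(b)-5\cdot10^4h.
\end{align*}

Put $\gamma\df\gamma^1+\gamma^2$ and $J\df J^1+J^2$. Then $\dv J=b$, and $Q_\gamma\leq Q_c$ by item~\ref{it:dom}. The two parts live on disjoint vertex sets, so their energies add, and $\cE_\gamma(J)\leq10^5E_c(b)$.
\end{proofof}

\section{Conclusion and open problems}
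\label{sec:concl}

We have shown that splitting vertices improves the cut distance between two graphs of the same order by at most an absolute factor. In particular, any upper bound on $\dcut$ for such a pair, for example one obtained from subgraph densities or from sampling, is realized by a bijection up to that factor.

\medskip
The first remaining question is the value of the best constant. For weighted graphs it lies between $2$ and $3\cdot10^6$, by Example~\ref{ex:two} and Theorem~\ref{thm:main}. Our numerical choices can certainly be improved. However, both theorems quoted from functional analysis lose constant factors, so reaching Lov\'asz's value $2$, if it is correct, will presumably require a different argument.

\medskip
Second, can the factor $m$ be removed from Theorem~\ref{thm:simultaneous}? This would follow if every coupling $X$ admitted a permutation that is thin in the sense of~\cite{ACR23}: for every subset of the $2n$ vertices, the number of matched pairs that it separates is at most a constant times the $X$-weight of the pairs that it separates. Lemma~\ref{lem:matching} controls the separated pairs only through one quadratic form chosen in advance. For the same reason, our proof does not cover the cut distance of $k$-uniform hypergraphs defined by vertex colorings when $k\geq3$. There the relevant form is $k$-linear, and Theorem~\ref{thm:GT} does not apply.

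\medskip
Finally, Theorem~\ref{thm:KLS} enters our proof as an existence statement. It would be useful to have a polynomial time procedure that, given the two graphs and a coupling, finds a permutation with the guarantee of Theorem~\ref{thm:simultaneous}.

\end{document}
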